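# Controlling coupled heat equations away from the coupling region, without geometric control conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study cascades of heat equations in a domain of dimension $d\ge2$. One component is observed, on a measurable space-time set disjoint from the coupling region. We prove observability, and hence null controllability, in every positive time and with no geometric control condition, in two cases. In the first, the coupling has a corner and the diffusion coefficients are arbitrary. In the second, the coupling contains a nonnegative radial bump and the diffusion coefficients are equal. We also treat Lions' insensitizing problem with disjoint control and observation regions. Exact insensitizing controls exist when the observation region has a corner, and they can fail to exist when it is a ball.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set with $C^2$ boundary. Equations on $\Omega$ carry homogeneous Dirichlet conditions, and $\|\cdot\|$ is the $L^2(\Omega)$ norm. Consider solutions $U=(u_1,\dots,u_n)$ of

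$$\partial_tu_j=b_j\Delta u_j+q_j(x)u_{j+1}\quad(1\le j<n),\qquad \partial_tu_n=b_n\Delta u_n, \tag{1}$$

where $\operatorname{Re}b_j>0$ and $q_j\in L^\infty(\Omega)$. Given $\mathcal D\subset\Omega\times(0,T)$ of positive measure, we ask whether

$$\|U(T)\|\le C\int_{\mathcal D}|u_1|\,dx\,dt\qquad\text{for all }U(0)\in L^2(\Omega)^n. \tag{2}$$

By the usual duality, (2) gives null controllability of

$$\partial_ty_1=b_1\Delta y_1+f,\qquad \partial_ty_{j+1}=b_{j+1}\Delta y_{j+1}+q_jy_j,$$

with one bounded control $f$ supported in the time reflection of $\mathcal D$.

### Previous results

Fu, Wang, Yu and Zhu [14] proved single-component observability from measurable sets for one strongly coupled system: the heat equation with a complex coefficient, observed through its real part. Chen and Le Balc'h [9] then showed that a Kalman condition characterizes such observability for general constant matrices. Time-dependent matrices are treated in [1], with open control sets. These proofs work mode by mode, so they need couplings independent of $x$.

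For couplings depending on $x$, Carleman estimates apply when the couplings are bounded away from zero on an open part of the control region [25, 15]. See [13] for measurable sets. The case of **disjoint** coupling and control regions is a long-standing problem, already for $n=2$, $b_1=b_2=1$ and $q_1=1_{\mathcal O}$; see [3, 2]. The known results are these.

- Approximate controllability holds for $q_1=1_{\mathcal O}$ (Kavian and de Teresa [17]).
- In dimension one, null controllability holds for $q_1=1_{\mathcal O}$ (Rosier and de Teresa [24]). General couplings can produce a positive or infinite minimal time [4, 8, 19]. One-dimensional methods also extend to product geometries; see [6].
- In general domains, null controllability is known when *both* regions satisfy the geometric control condition for waves (Alabau-Boussouira and Léautaud [2]; see also [11]).

To my knowledge, null controllability was not known for any pair of small disjoint regions in a general domain of dimension $d\ge2$.

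### New results

**Definition.** Let $q\in L^\infty(\Omega)$ vanish on a connected open set $G\subset\Omega$. We say that $q$ has a *corner at $x_0\in\Omega$, seen from $G$*, if there are real-analytic functions $a,\rho_1,\rho_2$ near $x_0$, with $\rho_1,\rho_2$ real-valued, such that:

1. $a(x_0)\ne0$, $\rho_j(x_0)=0$, $\nabla\rho_j(x_0)\neq0$, and the hypersurfaces $\{\rho_1=0\}$ and $\{\rho_2=0\}$ have different germs at $x_0$.
2. Every neighbourhood of $x_0$ contains a connected open set $W$ on which $q=a$, and balls $V_j$ centred on $\{\rho_j=0\}$, such that $V_j\cap\{\rho_j>0\}\subset W$ and $V_j\cap\{\rho_j<0\}\subset G$ for $j=1,2$.

For example, let $\overline{\mathcal O}\subset\Omega$. Then $1_{\mathcal O}$ has a corner seen from $\Omega\setminus\overline{\mathcal O}$ if $\mathcal O$ is a convex polytope, a half-ball or a finite circular cylinder. The two hypersurfaces may be tangent, so a planar stadium also qualifies.

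**Theorem 1 (corners).** *Put $G_n=\Omega$. Suppose that for each $j<n$ the coupling $q_j$ vanishes on a connected open set $G_j$ and has a corner, seen from $G_j$, at a point of $G_{j+1}$. Then (2) holds for every $T>0$ and every $\mathcal D\subset G_1\times(0,T)$ of positive measure.*

*If $b_1\notin\mathbb R$, one may replace $u_1$ by $\operatorname{Re}u_1$ in (2). If $\mathcal D=\omega\times(0,T)$ and $T\le1$, one may take $C=\exp(C_pT^{-p})$ for any $p>1$.*

For two equations, a single corner seen from the observation set is therefore enough. Nothing is assumed about the sign or regularity of the coupling elsewhere, or about $b_1/b_2$. In contrast with dimension one, there is no minimal time. The case $n=1$ is the result of [14].

For equal diffusion coefficients, a second argument covers couplings without corners.

**Theorem 2 (radial bumps).** *Let $n=2$ and $b_1=b_2>0$, and let $q=q_1$ vanish on a connected open set $G$. Suppose that $B(x_0,R')\subset\Omega$ and $\{R<|x-x_0|<R'\}\subset G$, where $0<R<R'$. Suppose that on $B(x_0,R)$ the coupling is a real function of $r=|x-x_0|$ satisfying*

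$$c\,q_0(r)\le q(r)\le C\,q_0(r),\qquad q_0(r)\ge \exp\big(-(R-r)^{-m}\big),$$

*where $q_0$ is bounded and nonincreasing, $c>0$ and $m\geq1$. Then (2) holds for every $T>0$ and every $\mathcal D\subset G\times(0,T)$ of positive measure.*

This includes the indicator of a ball and the standard $C_c^\infty$ bump. No symmetry of $\Omega$ is assumed. In particular,

$$\partial_ty-\Delta y=1_\omega f,\qquad \partial_tz-\Delta z=1_{\mathcal O}\,y$$

is null controllable in every time, for **every ball or convex polytope** $\mathcal O\Subset\Omega$ and **every** $\omega\subset\Omega\setminus\overline{\mathcal O}$ of positive measure.

We next consider Lions' insensitizing problem [21]. With real-valued data, let

$$\partial_ty_\varepsilon-\Delta y_\varepsilon=\xi+1_\omega f,\qquad y_\varepsilon(0)=\varepsilon\hat y.$$

The control $f$ is *insensitizing* if $\frac{d}{d\varepsilon}\big|_{\varepsilon=0}\int_0^T\!\int_{\mathcal O}y_\varepsilon^2=0$ for every $\hat y\in L^2(\Omega)$. De Teresa [25] proved that such controls exist when $\omega\cap\mathcal O\ne\emptyset$ and $\xi$ decays exponentially at $t=0$. For disjoint regions the approximate problem was solved in [17]. To my knowledge, the exact problem has remained open. Its answer depends on the shape of $\mathcal O$.

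**Theorem 3 (insensitizing controls).** *Suppose that $1_{\mathcal O}$ has a corner seen from $G$, and that $\omega\subset G$ has positive measure. If $\int_0^Te^{t^{-p}}\|\xi(t)\|\,dt<\infty$ for some $p>1$, then there is an insensitizing control $f\in L^\infty(\omega\times(0,T))$.*

**Theorem 4 (the corner hypothesis cannot be dropped).** *Let $\Omega$ be the unit ball, $\mathcal O=B(0,R)$ and $\omega=\Omega\setminus\overline{\mathcal O}$.*

*(a) Given $T>0$, for a dense $G_\delta$ set of $R\in(0,1)$ there is a source $\xi\in L^2$, supported in $T/3\le t\le2T/3$, that has no insensitizing control in $L^2(\omega\times(0,T))$.*

*(b) Let $n=2$ and $q_1=1_{\mathcal O}$, and let $b_1\neq b_2$ be positive. For a dense set of $R$, system (1) has a nonzero solution with $u_1=0$ on $\omega\times(0,\infty)$.*

I do not settle the case of an arbitrary coupling $q\ge0$ with $b_1=b_2$.

### Ideas and credits

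Theorem 1 was suggested by the fact that corners always scatter [7, 12, 20]. Null controllability requires a quantitative version that is uniform in the solution and nearly of Hölder type. We obtain it from a Taylor expansion at the corner, using a positivity argument of Render [23]. The expansion may lose a factor $N^{CN}$ at order $N$, and parabolic dissipation absorbs this loss.

The passage to an elliptic equation in one more variable goes back to Landis and Oleinik. The iteration in time is a variant of the methods of [18, 22, 5]. Theorem 4 adapts the radial transmission eigenfunctions of Colton and Monk [10].

## 2. Negligible sequences

Fix $\kappa\in(0,1)$. We consider objects indexed by a sequence of numbers $K\to\infty$, and we put $h=K^{-\kappa}$. Constants, open sets and coefficients never depend on $K$.

A sequence of numbers $z$ is called

- *moderate* if, for some $\gamma<1$, eventually $|z|\le\exp(K^\gamma)$;
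- *negligible* if, for every $\gamma<1$, eventually $|z|\le\exp(-K^\gamma)$.

Thus $e^{C/h}$ is moderate. A positive power of a negligible sequence is negligible, and so is its product with a moderate sequence. A sequence of functions on an open set is moderate, or negligible, if its $L^2$ norm on each compact subset is. For holomorphic functions, the same then holds for the local suprema of all derivatives.

We use three standard results.

**(A) Propagation of smallness.** Let $V\subset\mathbb C^m$ be open and connected, let $Q\subset V\cap\mathbb R^m$ and $Q'\subset V$ be compact, and let $\eta>0$. There are $C>0$, $\theta\in(0,1)$ and a compact $Q''\subset V$ such that

$$\sup_{Q'}|f|\le C\|f\|_{L^1(F)}^\theta\,\sup_{Q''}|f|^{1-\theta}$$

for every holomorphic $f$ on $V$ and every measurable $F\subset Q$ with $|F|\ge\eta$. This is the estimate of [26] (see also [5]), combined with the two-constants theorem. Hence a moderate holomorphic sequence that is negligible on such sets $F$ is negligible on $V$.

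**(B) Analytic extension.** Let $L$ be elliptic with constant complex coefficients. Solutions of $Lf=0$ on an open set $V\subset\mathbb R^m$ extend holomorphically to a complex neighbourhood depending only on $L$ and $V$. The extension is locally bounded by $L^2$ norms of $f$ on compact subsets of $V$ [16]. Hence, if $V$ is connected, a moderate solution that is negligible on a nonempty open subset is negligible on $V$.

**(C) Spectral inequality** [18, 5]. Let $B\subset\Omega$ be a ball. If $y$ is a sum of Dirichlet eigenfunctions with eigenvalues at most $\Lambda$, then $\|y\|\le Ce^{C\sqrt\Lambda}\|y\|_{L^2(B)}$.

Theorems 1 and 3 use the regularity of $\partial\Omega$ only through (C). They therefore also hold on the Lipschitz, locally star-shaped domains of [5, 14].

Choose $\theta_0\in(0,\pi/2)$ and $\beta\geq0$ so that the semigroup of (1) is holomorphic, with norm at most $e^{\beta|t|}$, for $|\arg t|<\theta_0$. Put

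$$S=\{\tau\in\mathbb C:\ |\arg\tau|<\theta_0,\ 0<\operatorname{Re}\tau<1\}.$$

A *family* is a sequence of holomorphic maps $y:hS\to L^2(\Omega)$ such that $\sup_{\tau\in Q}\|y(h\tau)\|$ is moderate for each compact $Q\subset S$. A family is

- *negligible on* an open set $V\subset\Omega$ if $y(x,h\tau)$ is negligible on $V\times S$;
- *globally negligible* if $\sup_{\tau\in J}\|y(h\tau)\|$ is negligible for each compact $J\subset(0,1)$.

For a family $y$ and a constant $\alpha$ with $|\alpha|=1$, define

$$\tilde y(x,s,t)=\sum_{k\ge0}\frac{(\alpha s^2)^k}{(2k)!}\,\partial_t^ky(x,t),\qquad s\in\mathbb R. \tag{3}$$

Let $t/h$ stay in a compact subset of $S$. By Cauchy's inequalities and $k!/(2k)!\le1/k!$, the transform (3) increases local bounds by a factor at most $e^{Cs^2/h}$. It therefore preserves moderateness and negligibility. Moreover $\tilde y|_{s=0}=y$, and the equation $\partial_ty=b\Delta y+f$ becomes

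$$\big(\Delta-(\alpha b)^{-1}\partial_s^2\big)\tilde y=-\tilde f/b. \tag{4}$$

This operator is elliptic when $\alpha b\notin[0,\infty)$. For finitely many nonzero values of $b$, we can choose one $\alpha$ that makes all of them elliptic.

**Lemma 1.** *Let $b\ne0$, and let a family $y$ solve $\partial_ty=b\Delta y$ in a connected open set $V$. Then $y(x,h\tau)$ extends to a moderate holomorphic function on $V'\times S$, where $V'$ is a fixed connected complex neighbourhood of $V$. The extension is negligible in each of the following cases:*

*(i) $y$ is negligible on a nonempty open subset of $V$;*

*(ii) $\int_F|y|\le e^{-K}$ for sets $F\subset B\times(0,h)$ with $|F|\ge\eta h$, where $B\Subset V$ and $\eta>0$ are fixed.*

*Proof.* Apply (B) to $\tilde y$ and set $s=0$. The extension operator is linear and continuous, so it preserves holomorphy in $\tau$. Now apply (A) in the variables $(x,\tau)$. In case (ii), first discard the part of $F$ where $t/h$ is close to $0$ or $1$, keeping measure at least $\eta h/2$. ∎

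**Lemma 2.** *Let $\operatorname{Re}b>0$, and let a family $y$ solve the Dirichlet problem $\partial_ty=b\Delta y+f$ in $\Omega$. If $f$ is globally negligible and $y$ is negligible on some ball, then $y$ is globally negligible.*

*Proof.* Fix a small $\varepsilon>0$ and let $2\varepsilon h\le t\le(1-\varepsilon)h$. By Duhamel's formula, $y(t)-e^{\varepsilon hb\Delta}y(t-\varepsilon h)$ has negligible norm. Hence the part of $y(t)$ with eigenvalues above $\Lambda=K/h$ has negligible norm. The remaining part is then negligible on a ball. Since $\sqrt\Lambda=K^{(1+\kappa)/2}$, the factor in (C) is moderate, and the lemma follows. ∎

## 3. Reduction to one short time step

Fix a ball $B\Subset\Omega$ and $\eta>0$. Consider the following property of (1).

**(P)** If $K\to\infty$, $\|U(0)\|\le1$, and $\int_F|u_1|\le e^{-K}$ for sets $F\subset B\times(0,h)$ with $|F|\ge\eta h$, then $\|U(h)\|$ is negligible.

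**Lemma 3.** *Assume (P), and let $p>1/\kappa$. There is $C$ such that, for all $T>0$ and all $\mathcal D\subset B\times(0,T)$ with $|\mathcal D|\ge3\eta T$,*

$$\|U(T)\|\le \exp\big(C(1+T+T^{-p})\big)\int_{\mathcal D}|u_1|.$$

*Proof.* Put $\gamma=1-\kappa+1/p<1$. There is $K_*\ge1$ such that, for $K\ge K_*$, the inequalities assumed in (P) imply $\|U(h)\|\le\exp(-K^\gamma)$. Otherwise we would obtain a sequence contradicting (P).

We may assume $U(T)\neq0$. Take any $A>\int_{\mathcal D}|u_1|$ and define the nonincreasing function

$$K(t)=\log\big(e^{-\beta t}\|U(t)\|/A\big).$$

It suffices to prove $K(T)\le C(1+T^{-p})$. So we may assume that $K(T)\ge K_*$ and $|B|K(T)^{-\kappa}\le\eta T$.

Define $t_0=0$, $K_i=K(t_i)$, $h_i=K_i^{-\kappa}$ and $t_{i+1}=t_i+h_i$, for as long as $t_{i+1}\le T$. There are finitely many steps, because $h_i$ is nondecreasing. Call step $i$ *good* if

$$|\mathcal D\cap(B\times(t_i,t_{i+1}))|\ge\eta h_i.$$

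The part of $\mathcal D$ lying in the other steps has measure at most $\eta T$. So does the part lying after the last step. Hence the good steps have total length at least $\eta T/|B|$.

At a good step, apply the first paragraph to $U(t_i+\cdot)/\|U(t_i)\|$. This gives $K_{i+1}\le K_i-K_i^\gamma$, and therefore

$$K_{i+1}^{-1/p}-K_i^{-1/p}\ge p^{-1}K_i^{\gamma-1-1/p}=h_i/p.$$

At the other steps the left side is nonnegative. Summing gives $K(T)^{-1/p}\ge\eta T/(p|B|)$, as required. ∎

The proof is unchanged if $u_1$ is replaced by $\operatorname{Re}u_1$.

## 4. Quantitative uniqueness at a corner

For a homogeneous polynomial $g$ on $\mathbb R^d$ with complex coefficients, let $|g|_\infty$ be its supremum on the unit sphere. If $g$ has degree $m$, Bernstein's inequality on great circles bounds its tangential derivatives by $m|g|_\infty$. With Euler's identity this gives $|\partial_ig|_\infty\le2m|g|_\infty$.

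**Lemma 4.** *Let $\ell_1,\ell_2$ be nonzero real linear forms, and put $P_4=\ell_1^2\ell_2^2$. For every homogeneous polynomial $g$ of degree $m$,*

$$|g|_\infty\le C(m+1)^{d+3}\,|\Delta^2(P_4g)|_\infty.$$

*Proof.* Write $P_4g=\sum_{j\ge0}|x|^{2j}H_{m+4-2j}$, where $H_l$ is harmonic and homogeneous of degree $l$. We have

$$\Delta(|x|^{2j}H_l)=2j(2j+2l+d-2)|x|^{2j-2}H_l.$$

So on the sphere $\Delta^2(P_4g)=\sum_{j\ge2}c_jH_{m+4-2j}$, with $c_j\ge1$. On the sphere, $g$ is orthogonal to $H_{m+4}$ and $H_{m+2}$. Thus

$$\int_{\mathbb S^{d-1}}P_4|g|^2=\Big\langle\sum_{j\ge2}H_{m+4-2j},\,g\Big\rangle\le C|\Delta^2(P_4g)|_\infty|g|_\infty.$$

By Bernstein's inequality, $|g|\ge|g|_\infty/2$ on a spherical cap of radius $r=1/(2m+2)$. For a small $c$ independent of $m$, both $|\ell_1|$ and $|\ell_2|$ exceed $cr$ on at least half of this cap. Since $P_4\ge0$, the left side is at least $c'r^{d+3}|g|_\infty^2$. ∎

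**Proposition 5.** *Let $b_1,b_2$ be any nonzero complex numbers. Let $q$ have a corner at $x_0$ seen from $G$, and let $V\subset\Omega$ be a connected open neighbourhood of $x_0$. Suppose that families $u,v$ satisfy*

$$\partial_tv=b_1\Delta v+qu,\qquad\partial_tu=b_2\Delta u\qquad\text{in }V.$$

*If $v$ is negligible on $G\cap V$, then $u$ is negligible on $V$.*

*Proof.* Take $x_0=0$. Apply (3) at times $t=h\tau_K$, where $\tau_K$ is an arbitrary sequence in a compact subset of $S$. We drop the tildes and multiply $q$ and $a$ by $-1/b_1$. By (4), we obtain moderate functions of $(x,s)$ with

$$L_1v=qu,\qquad L_2u=0,$$

where $L_j=\Delta+c_j\partial_s^2$ is elliptic and $v$ is negligible on $(G\cap V)\times\mathbb R$.

We will show that $u$ is negligible in a fixed complex neighbourhood of $(0,0)$. Since $\tau_K$ is arbitrary, the original family $u$ is then negligible near $0$, and Lemma 1 finishes the proof. All neighbourhoods below are independent of $K$ and of the solutions.

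*Step 1: the Cauchy problems on the two faces have almost the same solution.* By (B), $u$ is holomorphic and moderate near $(0,0)$. The hypersurfaces $\{\rho_j=0\}$ are noncharacteristic for $L_1$ at the origin, because $\nabla\rho_j(0)$ is real and nonzero. The linear Cauchy–Kovalevskaya theorem [16, §9.4] gives holomorphic solutions of

$$L_1v_j=au,\qquad v_j=\rho_j^2w_j\qquad(j=1,2).$$

They exist on a fixed polydisc $\Pi$ and depend linearly and continuously on $u$. So $v_j$ and $w_j$ are moderate.

Choose $W,V_1,V_2$ as in the definition of a corner, and an interval $I\ni0$, so small that their products with $I$ lie in $\Pi$. Since $v_j$ has zero Cauchy data on $\{\rho_j=0\}$,

$$L_1\big(v-1_{\{\rho_j>0\}}v_j\big)=0\quad\text{in }V_j\times I.$$

This solution is negligible where $\rho_j<0$. By (B) it is negligible on all of $V_j\times I$.

Next, $L_1(v-v_j)=0$ in the connected set $W\times I$, and we have just shown that $v-v_j$ is negligible on an open subset. So $v-v_j$ is negligible on $W\times I$ for both $j$. By (A), $v_1-v_2$ is negligible on $\Pi$.

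*Step 2: division by both faces.* Use local real-analytic coordinates $(y,\rho_2)$ for $x$. On a smaller polydisc, write

$$w_1=r_0(y,s)+\rho_2\,r_1(y,s)+\rho_2^2w,$$

with $r_0,r_1,w$ holomorphic and moderate. Then

$$\rho_1^2(r_0+\rho_2r_1)=(v_1-v_2)+\rho_2^2(w_2-\rho_1^2w). \tag{5}$$

The restriction of $\rho_1$ to $\{\rho_2=0\}$ is not identically zero, because the two germs differ. Setting $\rho_2=0$ in (5) shows that $r_0$ is negligible wherever this restriction is nonzero. By (A), $r_0$ is negligible everywhere. Differentiating (5) in $\rho_2$ and arguing in the same way shows that $r_1$ is negligible. Hence

$$v_1-Pw\ \text{ is negligible},\qquad P:=\rho_1^2\rho_2^2.$$

Return to the original coordinates. The operator

$$\mathcal L=aL_2a^{-1}L_1=\Delta^2+\sum_{|\zeta|\le3,\ j\le4}a_{\zeta j}(x)\,\partial_x^\zeta\partial_s^j$$

has analytic coefficients and annihilates $v_1$. So $F:=\mathcal L(Pw)$ is negligible.

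*Step 3: recovering $w$ from $F$.* Fix a small $r\in(0,1)$. On the complex set $\{|x|\le r,\ |s|\le r\}$ we have $|w|\le M$ and $|F|\le\varepsilon$, with $M$ moderate and $\varepsilon$ negligible.

Expand $w=\sum w_m$, $F=\sum F_m$ and $P=\sum_{l\ge4}P_l$ into parts homogeneous in $x$. The leading part $P_4$ has the form required in Lemma 4. For real $|x|=1$ and $|s|\le r$, Cauchy's inequalities give $|w_m|\le Mr^{-m}$ and $|F_m|\le\varepsilon r^{-m}$.

The part of degree $m$ of the equation $\mathcal L(Pw)=F$ is

$$\Delta^2(P_4w_m)=F_m-R_m.$$

Here $R_m$ is a sum of terms $a^{(i)}\partial_x^\zeta\partial_s^j(P_lw_k)$ with $i+l+k-|\zeta|=m$, where $a^{(i)}$ is the part of degree $i$ of a coefficient of $\mathcal L$. In each term either $|\zeta|\le3$ or $l\ge5$, so $k<m$. For each $k$ there are at most $C(m+1)$ terms, and $|a^{(i)}|_\infty|P_l|_\infty\le C^{m-k}$.

Fix an integer $N\ge2$. For $0\le m\le N$ put

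$$A_m=\sup\big\{|w_m(\cdot,s)|_\infty:\ s\in\mathbb C,\ |s|\le r(1-\tfrac m{2N})\big\}.$$

Each derivative in $R_m$ costs a factor at most $CN$, by Bernstein's inequality in $x$ and Cauchy's inequality in $s$. Lemma 4 therefore gives

$$A_m\le N^{C}\Big(C^m\varepsilon+\sum_{k<m}C^{m-k}A_k\Big),$$

with $C$ independent of $N$. By induction, $A_m\le C^m(1+N^C)^{m+1}\varepsilon$. Hence, for real $|x|\le r/2$ and $|s|\le r/2$,

$$|w(x,s)|\le N^{C'N}\varepsilon+2^{-N}M. \tag{6}$$

Take $N=\lceil K^\gamma\rceil$ with $\gamma<1$. The first term in (6) is negligible. If $\gamma$ is close enough to $1$, the second is eventually at most $\exp(-K^\gamma/2)$. So $w$ is negligible on a real neighbourhood of the origin, and by (A) on a complex one. The same follows for $v_1$, and then for $u=a^{-1}L_1v_1$. ∎

## 5. Proofs of Theorems 1 and 3

### Proof of Theorem 1

After shrinking $\mathcal D$, we may assume that $\mathcal D\subset B\times(0,T)$ for a ball $B\Subset G_1$. We verify (P) for every $\kappa\in(0,1)$ and $\eta>0$. Lemma 3 then gives (2) and the stated cost.

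Under the hypotheses of (P), every $u_j$ is a family. By Lemma 1, $u_1$ is negligible on $G_1$. Suppose that $u_j$ is negligible on $G_j$, with $j<n$. The component $u_{j+1}$ solves a homogeneous heat equation on $G_{j+1}$, which contains the corner of $q_j$. By Proposition 5, $u_{j+1}$ is negligible on $G_{j+1}$.

Thus every component is negligible on some ball. Applying Lemma 2 to $u_n,u_{n-1},\dots,u_1$ in turn shows that $U$ is globally negligible. Since $\|U(h)\|\le e^\beta\|U(h/2)\|$, property (P) holds.

Now suppose that $b_1\notin\mathbb R$ and that only $\operatorname{Re}u_1$ is observed. Put

$$y(x,t)=\tfrac12\big(u_1(x,t)+\overline{u_1(x,\bar t)}\big).$$

Both summands solve homogeneous heat equations on $G_1$. By Lemma 1 and (A), $y$ has a negligible holomorphic extension there. On $G_1$,

$$(\partial_t-\bar b_1\Delta)y=\tfrac12(1-\bar b_1/b_1)\,\partial_tu_1,$$

so $\partial_tu_1$ is negligible on $G_1$. The components of $\partial_tU$ are families and solve (1). The preceding argument shows that $\partial_tU$ is globally negligible. The generator of (1) is triangular with invertible diagonal, so it has a bounded inverse. Hence $U$ is globally negligible, and we conclude as before. ∎

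### Proof of Theorem 3

For $\hat y\in L^2(\Omega)$, define $u$ and $v$ by

$$u(t)=e^{t\Delta}\hat y,\qquad-\partial_tv-\Delta v=1_{\mathcal O}u,\qquad v(T)=0. \tag{7}$$

Integration by parts shows that $f$ is insensitizing if and only if

$$\int_0^T\!\!\int_\omega fv=-\int_0^T\!\!\int_\Omega\xi v\qquad\text{for all }\hat y. \tag{8}$$

The operator $\mathcal R=\int_0^\infty e^{s\Delta}1_{\mathcal O}e^{s\Delta}\,ds$ is bounded, and

$$v(t)=\mathcal Ru(t)-e^{(T-t)\Delta}\mathcal Ru(T).$$

So $v$ is holomorphic for $0<\operatorname{Re}t<T$, and $\|v(t)\|\le C\|u(\operatorname{Re}t)\|$.

Choose a ball $B\Subset G$ with $|\omega\cap B|>0$. Consider intervals $[t_0,t_0+h]\subset[0,T]$ with $\|u(t_0)\|\le1$. After a translation in time, $u$ and $v$ are families. Suppose that $v$ satisfies the smallness hypothesis imposed on $u_1$ in (P).

By Lemma 1, $v$ is negligible on $G$. Proposition 5, with $b_1=-1$, $b_2=1$ and $q=-1_{\mathcal O}$, shows that $u$ is negligible near the corner. By Lemma 2, $\|u(t_0+h)\|$ is negligible.

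This is (P), with $\|u\|$ in place of $\|U\|$ and $v$ in place of $u_1$. The proof of Lemma 3 now applies on each interval $[0,t]$. For $1<p'<p$ and $0<t\leq T$, it gives

$$\|v(t)\|\le C\|u(t)\|\le C\exp(Ct^{-p'})\,\|v\|_{L^1(\omega\times(0,T))}.$$

Hence the right side of (8) is bounded by $C\|v\|_{L^1(\omega\times(0,T))}$. The Hahn–Banach theorem gives $f\in L^\infty$ satisfying (8). ∎

## 6. Proof of Theorem 2

After translating, rescaling and increasing $m$, we may assume that $b_1=b_2=1$, $x_0=0$ and $R<1<R'$. Write $B_r=B(0,r)$ and $(v,u)=(u_1,u_2)$. Set

$$\sigma=\frac1{m+2},\quad\delta=\frac\sigma4,\quad\kappa=\frac\delta2,\qquad\lambda=\sqrt{K/h},\quad N=\lfloor\lambda^{1+\delta}\rfloor,\quad\Theta=\lambda^{1-\delta}.$$

Then $e^{CN}$ is moderate. So is $e^{C\Theta^2/h}$, because $\Theta^2/h=K^{1-\kappa\delta}$. The notation $O(\lambda^{-\infty})$ means $O(\lambda^{-j})$ for every $j$.

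Smallness of $v$ outside the bump imposes one scalar equation on each spherical harmonic component of $u$. We will invert these equations approximately, accurately enough to control $u$ on all of $\Omega$.

### 6.1 Bessel estimates

For an integer $\ell\ge0$, put $\nu=\ell+d/2-1$ and $\mu=\max(\nu,1)$. Define the even entire functions

$$f(x)=f_\ell(x)=\Gamma(\nu+1)(2/x)^\nu J_\nu(x),\qquad g(k)=g_\ell(k)=\int_0^Rq(r)f(kr)^2r^{2\nu+1}\,dr.$$

Note that $g>0$ on $\mathbb R$. All constants below are independent of $\ell$. We use the following classical facts [27].

- $f''+(2\nu+1)f'/x+f=0$, and $|f|,|f'|\le e^{|\operatorname{Im}x|}$.
- $f(x)=\prod_i(1-x^2/j_i^2)$, with $j_i>\mu$ and $\sum_i j_i^{-2}=1/(4\nu+4)$.
- On $(0,\infty)$, $|J_\nu|\le1$. If $\nu\ge1$, then also $|J_\nu'|\le1$ and $J_\nu(\nu)\ge c\nu^{-1/3}$.

For $\vartheta<1$ and complex $|x|\le\vartheta\mu$, the product formula gives

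$$\Big|\frac{f'(x)}{f(x)}\Big|\le\frac{|x|}{2(1-\vartheta^2)(\nu+1)}. \tag{9}$$

**Lemma 6.** *Let $k\in\mathbb R$ and $w\in\mathbb C$.*

*(a) $|g(k+w)|\le Ce^{C|w|}g(k)$.*

*(b) $|g(k+w)|\ge\frac12e^{-C|w|}g(k)$ if $|w|\le c$. When $|k|\le\mu$, the same holds for $|w|\le c\mu^\sigma$.*

*Proof.* (a) Put $E=|f|+|f'|$. The differential equation gives $|f''|\le6E$ on $\mathbb C$; for $|x|\le\mu/2$ one also uses (9). By Gronwall's lemma, $E(x+w)\le e^{7|w|}E(x)$. We claim that

$$\int_0^YE^2x^{2\nu+1}dx\le C\int_0^Yf^2x^{2\nu+1}dx\qquad\text{for all }Y>0. \tag{10}$$

On $[0,\mu/2]$, (9) gives $E\le2|f|$. If $Y>\mu/2$, divide $[\mu/4,Y]$ into intervals of length between $\varepsilon$ and $2\varepsilon$, where $\varepsilon$ is a small absolute constant. On each interval, $E$ and $x^{2\nu+1}$ vary by bounded factors. There $f$ differs from a tangent line by $O(\varepsilon^2E)$, while the mean square of that line is at least $c\varepsilon^2E^2$. This proves (10).

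Since $q_0$ is a superposition of indicators of intervals starting at $0$, (10) gives $\int_0^Rq(r)E(kr)^2r^{2\nu+1}dr\le Cg(k)$. Together with the Gronwall bound, this proves (a).

(b) The first assertion follows from (a) and Cauchy's estimate for $g'$. For the second we may assume that $\nu$ is large, so $\mu=\nu$. Put

$$\Lambda(r)=2\int_k^{k+w}r\,\frac{f'}{f}(zr)\,dz,\qquad0\le r\le R.$$

Here $|zr|\le\frac{1+R}2\nu$. By (9) and Cauchy's estimate, $|f'/f|\le C$ and $|(f'/f)'|\le C/\nu$ in that disc. Hence $|\Lambda|+|\Lambda'|\le C|w|$. Also

$$\frac{g(k+w)}{g(k)}=e^{\Lambda(R)}\int_0^Re^{\Lambda(r)-\Lambda(R)}\,d\mathsf p(r), \tag{11}$$

where $\mathsf p$ is the probability measure with density $q(r)f(kr)^2r^{2\nu+1}/g(k)$.

We show that $\mathsf p$ concentrates near $R$. The function $y=xJ_\nu'/J_\nu=\nu+xf'/f$ satisfies $xy'=\nu^2-x^2-y^2$. It decreases on $(0,\nu)$, by the product formula. Hence $y\ge\sqrt{\nu^2-x^2}$ there, and

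$$\partial_r\log\big(f(kr)^2r^{2\nu+1}\big)\ge c_1\nu\qquad(0<r\le R),$$

with $c_1=2\sqrt{1-R^2}$.

Let $\varepsilon=\nu^{-\sigma}$, so that $\varepsilon^{-m}=\nu\varepsilon^2$. Bound $g(k)$ from below by the integral over $[R-2\varepsilon,R-\varepsilon]$. For $r\le R-4\varepsilon$ and large $\nu$, the density of $\mathsf p$ is then at most

$$C\varepsilon^{-1}e^{\varepsilon^{-m}}e^{-c_1\nu(R-r)/2}\le e^{-c_1\nu(R-r)/4}.$$

If $|w|\le c/\varepsilon$, the integral in (11) therefore differs from $1$ by at most $e^{4Cc}-1+O(1/\nu)$. This is less than $1/2$ for small $c$ and large $\nu$. ∎

### 6.2 An approximate inverse of $g_\ell$

**Lemma 7.** *For $\ell\le N$ there are even entire functions $X_\ell$ with $|X_\ell(k)|\le e^{CN+3\Theta|k|}$ and the following property. Put $Y_\ell=1-X_\ell g_\ell$. For every $j$, all sufficiently large $\lambda$, and all $\ell\le N$ and $0\le k\le\lambda$,*

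$$|Y_\ell(k)|\le\lambda^{-j},\qquad\text{and}\qquad|Y_\ell(k)|\le\lambda^{-j}e^{-j\mu}\ \text{ if }k\le\mu.$$

*Proof.* Put $M=8N$ and

$$\varphi(w)=\frac{\sin2\Theta w}{\pi w}\Big(\frac{\sin(\Theta w/M)}{\Theta w/M}\Big)^M,\qquad F=\frac{1_{[-2\lambda,2\lambda]}}{g},\qquad X_\ell=F*\varphi.$$

Since $g(0)\ge e^{-CN}$, Lemma 6(a) gives $F\le e^{CN}$. This yields the bound on $X_\ell$.

The Fourier transform of $\varphi$ is the convolution of $1_{[-2\Theta,2\Theta]}$ with a probability measure on $[-\Theta,\Theta]$. So it equals $1$ near $0$. Hence $\int\varphi=1$, and $\int w^i\varphi=0$ for $1\le i\le2N$.

Fix $k\in[0,\lambda]$ and an integer $1\le n\le2N$. Let $r$ be a radius allowed by Lemma 6(b); note that $r\le\lambda$. Let $\mathsf T(w)$ be the Taylor polynomial of $1/g(k+w)$ of degree $n-1$. For real $w$,

$$g(k)\,|F(k+w)-\mathsf T(w)|\le Ce^{Cr}\Big(\frac{2|w|}r\Big)^n\big(1+e^{C|w|}1_{\{|w|\le3\lambda\}}\big). \tag{12}$$

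For $|w|\le r/2$ this is Cauchy's estimate of the remainder. For $|w|>r/2$, bound $F$ by Lemma 6(a) and the coefficients of $\mathsf T$ by Cauchy's inequalities.

Put $y=\Theta w/(\sqrt3M)$. The inequality $|\sin x/x|\le(1+x^2/3)^{-1/2}$ gives

$$|\varphi(w)|\le\Theta(1+y^2)^{-M/2}.$$

Since $\lambda\ll M\le\Theta^2$, considering $|y|\le1$ and $|y|\ge1$ separately gives

$$e^{C|w|}1_{\{|w|\le3\lambda\}}\le C'(1+y^2)^{M/8}.$$

Bernoulli's inequality gives

$$|w|^n(1+y^2)^{-M/4}\le\big(\sqrt{6nM}/\Theta\big)^n.$$

Now integrate (12) against $|\varphi|$ and use the vanishing moments. We obtain

$$|Y_\ell(k)|\le CNe^{Cr}\Big(\frac{C\sqrt{nN}}{\Theta r}\Big)^n.$$

For the first claim, take $r=c$ and let $n$ be a large constant. For the second, take $r=c\mu^\sigma$ and $n=\lceil\mu\rceil+n_0$, with $n_0$ a large constant. The quantity in parentheses is then at most $C_{n_0}N^{1-\sigma}/\Theta\le\lambda^{-\delta}$. So $|Y_\ell(k)|\le CNe^{C\mu}\lambda^{-\delta(\mu+n_0)}$, which suffices. ∎

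### 6.3 Verification of (P)

Assume the hypotheses of (P), with $B\Subset G$. By Lemma 1, $v$ and its derivatives are negligible on $G$, and in particular near $\partial B_1$.

Fix $\tau\in(0,1)$ and put $t_0=\tau h$. We will show that $\|u(t_0)\|$ is negligible. As $\|u(t)\|$ decreases, $u$ is then globally negligible. By Lemma 2, so is $v$. This gives (P), and Lemma 3 gives Theorem 2.

Let $e_i$ be orthonormal Dirichlet eigenfunctions with eigenvalues $k_i^2$. Write $u(t_0)=\sum c_ie_i$, so that $|c_i|\le e^{-k_i^2t_0}$. Let $H$ run over a basis of real homogeneous harmonic polynomials that is orthonormal on the sphere, and write $\ell=\deg H$. In $B_1$,

$$e_i(x)=\sum_Ha_{iH}\,f_\ell(k_i|x|)H(x).$$

*Step 1: the information carried by $v$.* We claim that

$$\sum_{k_i\le\lambda}c_i\,a_{iH}\,Z(k_i)X_\ell(k_i)g_\ell(k_i)\quad\text{is negligible}, \tag{13}$$

uniformly over $\ell\le N$ and over even entire functions $Z$ with $|Z(k)|\le e^{2|k|}$.

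Write

$$W(x,k)=Z(k)X_\ell(k)f_\ell(k|x|)H(x)=\sum_{n\ge0}W_n(x)k^{2n}.$$

Since $(\Delta+k^2)W=0$, we have $\Delta W_0=0$ and $\Delta W_{n+1}=-W_n$. The bound $\|W(\cdot,k)\|_{C^1(\overline{B_1})}\le e^{CN+4\Theta|k|}$ and Cauchy's inequalities give

$$\|W_n\|_{C^1(\overline{B_1})}\le e^{CN}(C\Theta^2)^n/n!^2.$$

Put $u^{(n)}=(-\partial_t)^nu(t_0)$, and define $v^{(n)}$ likewise. Their $L^2$ norms are at most $Cn!(C/h)^n$, and $qu^{(n)}=-\Delta v^{(n)}-v^{(n+1)}$. Apply Green's formula and sum over $n$. The series converge absolutely and the interior terms telescope, so

$$\sum_n\int_{B_1}q\,u^{(n)}W_n=\sum_n\int_{\partial B_1}\big(v^{(n)}\partial_rW_n-W_n\partial_rv^{(n)}\big).$$

On $\partial B_1$ we have $|v^{(n)}|+|\nabla v^{(n)}|\le\varepsilon\,n!(C/h)^n$, with $\varepsilon$ negligible. So the right side is at most $\varepsilon e^{CN+C\Theta^2/h}$, which is negligible.

The left side equals $\sum_ic_i\int_{B_1}q\,e_i\,W(\cdot,k_i)$. Because $q$ is radial, this is the sum in (13) taken over all $i$. The terms with $k_i>\lambda$ contribute at most

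$$\sum_{k_i>\lambda}e^{CN+4\Theta k_i-k_i^2t_0}\le e^{CN+C\Theta^2/h}\,e^{-\tau K/2}\sum_ie^{-k_i^2t_0/4}.$$

This is negligible, by Weyl's bound. So (13) holds.

*Step 2: the errors are small on all of $\Omega$.* For $k_i\le\lambda$, define

$$e_i^*(x)=\sum_{\deg H\le N}a_{iH}\,Y_\ell(k_i)f_\ell(k_i|x|)H(x).$$

This function solves $(\Delta+k_i^2)e_i^*=0$ on $\mathbb R^d$. Choose $\rho$ with $\Omega\subset B_\rho$. Let $Q$ be the ratio of the $L^2$ norms of $f_\ell(k|x|)H(x)$ on $B_\rho$ and on $B_1$.

If $k\le\mu$, then $|f|\le1$ on $\mathbb R$, and (9) gives $f(kr)\ge e^{-\mu}$ for $r\le1/2$. So $Q\le Ce^{C\mu}$.

If $\mu<k\le\lambda$, the stated bounds on $J_\nu$ give $\int_0^\mu J_\nu^2\,x\,dx\ge c$. So

$$Q^2=\int_0^{k\rho}J_\nu^2\,x\,dx\Big/\int_0^kJ_\nu^2\,x\,dx\le C\lambda^2.$$

Each term in the expansion of $e_i$ has norm at most $1$ in $L^2(B_1)$, and $e_i^*$ has at most $CN^d$ terms. Lemma 7 now gives, uniformly in $i$,

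$$\|e_i^*\|=O(\lambda^{-\infty}). \tag{14}$$

*Step 3: a small harmonic function.* Put $u_\lambda=\sum_{k_i\le\lambda}c_ie_i$. Since $\|u(t_0)-u_\lambda\|\le e^{-\tau K}$, it remains to show that $\|u_\lambda\|$ is negligible.

Suppose it is not. Along a subsequence, $1/\|u_\lambda\|$ is then moderate. Dividing the $c_i$ by $\|u_\lambda\|$, we may assume that $\|u_\lambda\|=1$, and (13) still holds. The function

$$\Psi(x,s)=\sum_{k_i\le\lambda}c_i\,(e_i-e_i^*)(x)\cosh(k_is)$$

is harmonic on $\Omega\times\mathbb R$. By (14) and Weyl's bound,

$$\|\Psi(\cdot,s)\|\le2e^{\lambda|s|},\qquad\|\Psi(\cdot,0)-u_\lambda\|=O(\lambda^{-\infty}). \tag{15}$$

For $|x|=r\le1$ and $|s|\le1$, the spherical harmonic components of $\Psi$ of degree $\ell\le N$ are uniformly negligible. This is (13) with $Z(k)=f_\ell(kr)\cosh(ks)$.

For $\ell>N$, (9) gives $e^{-\lambda}\le f_\ell(k_ir)\le1$ on $[0,1]$. So the part of $e_i$ of degree greater than $N$ has norm at most $e^\lambda2^{-N}$ in $L^2(B_{1/2})$. Since $N\gg\lambda$, we conclude that

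$$\|\Psi\|_{L^2(B_{1/2}\times(-1,1))}\le e^{-cN}.$$

By (15) and the inequalities in (A) and (B), a bound of the same form holds on each fixed compact subset of $\Omega\times\mathbb R$.

*Step 4: reaching the boundary.* Choose $r_0\le1/8$ such that $\Omega$ has an interior tangent ball of radius $r_0$ at each boundary point. Fix $y\in\partial\Omega$ with inner normal $\mathbf n$. For $r\le r_0$, let $\mathcal B(r,\vartheta)\subset\mathbb R^{d+1}$ be the ball with centre $(y+r\mathbf n,0)$ and radius $\vartheta r$.

By (15), $\|\Psi\|_{L^2(\mathcal B(r,1))}\le e^{\lambda r}$. For $0<\varepsilon\le1$ we have $\mathcal B(\varepsilon r,1/2)\subset\mathcal B(r,1-\varepsilon/2)$. The logarithm of the $L^2$ norm of a harmonic function on concentric balls is convex in the logarithm of the radius. Therefore

$$\|\Psi\|_{L^2(\mathcal B(r,1/2))}\le e^{-cNr}\quad\Longrightarrow\quad\|\Psi\|_{L^2(\mathcal B(\varepsilon r,1/2))}\le e^{-cN\varepsilon r/2+\lambda r}.$$

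If $\varepsilon\ge\lambda^{-\delta/2}$ and $\lambda$ is large, the last bound is at most $e^{-cN\varepsilon r/4}$. Start at $r=r_0$, where Step 3 applies, and iterate at most $\lceil4/\delta\rceil$ times. This gives, uniformly in $y$,

$$\|\Psi\|_{L^2(\mathcal B(r,1/2))}\le e^{-c'Nr}\qquad(\lambda^{-2}\le r\le r_0).$$

By the mean value property and Step 3, $\Psi(x,0)=O(\lambda^{-\infty})$ wherever $\operatorname{dist}(x,\partial\Omega)\ge\lambda^{-1-\delta/2}$. By (15), the $L^2$ norm of $u_\lambda$ on this set tends to $0$. On the remaining boundary layer, Hardy's inequality bounds its norm by

$$C\lambda^{-1-\delta/2}\|\nabla u_\lambda\|\le C\lambda^{-\delta/2}.$$

This contradicts $\|u_\lambda\|=1$, and Theorem 2 is proved. ∎

## 7. Proof of Theorem 4

Put $b=-1$ in case (a) and $b=b_2/b_1$ in case (b). Let $\phi$ and $\chi$ be the regular radial solutions of

$$(\Delta+1)\phi=0,\qquad(\Delta+b)\chi=0,\qquad\phi(0)=\chi(0)=1.$$

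The zeros of $\phi$ have asymptotic spacing $\pi$. If $b=-1$, then $\chi$ has no zeros. If $b>0$, its zeros have asymptotic spacing $\pi/\sqrt b\ne\pi$.

So every sufficiently long interval in $(0,\infty)$ contains two consecutive zeros of one function between which the other does not vanish. The Wronskian $\phi\chi'-\phi'\chi$ vanishes somewhere in the closed interval between these zeros. Hence its set $\mathcal Z$ of positive zeros is unbounded and has bounded gaps. It follows that, for every $k_0$, the radii

$$R=z/k\in(0,1),\qquad z\in\mathcal Z,\quad\phi(k)=0,\quad k\ge k_0, \tag{16}$$

are dense in $(0,1)$.

For such $R$, the function $e(x)=\phi(k|x|)$ is a Dirichlet eigenfunction of $\Omega$. Since the Wronskian vanishes at $kR$, there is a constant $c$ such that $\phi-c\chi$ has a double zero there. Thus

$$\psi(x)=\frac{\phi(k|x|)-c\,\chi(k|x|)}{(b-1)k^2}\,1_{\mathcal O}(x)$$

belongs to $H^2(\Omega)$, vanishes on $\omega$, and satisfies $(\Delta+bk^2)\psi=1_{\mathcal O}e$. In particular $\psi\neq0$.

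(b) Take $u_2=e^{-b_2k^2t}e$ and $u_1=-b_1^{-1}e^{-b_2k^2t}\psi$.

(a) For $\hat y=e$, the solution of (7) is

$$v(t)=-e^{-k^2t}\psi+e^{-k^2T}e^{(T-t)\Delta}\psi.$$

Let $I=(T/3,2T/3)$. Then

$$\|v\|_{L^2(\omega\times(0,T))}\le\sqrt T\,e^{-k^2T}\|\psi\|,\qquad\|v(t)\|\ge\big(e^{-2k^2T/3}-e^{-k^2T}\big)\|\psi\|\quad(t\in I).$$

Let $\mathcal U_j$ be the set of $R\in(0,1)$ for which some solution of (7) satisfies

$$\|v\|_{L^2(\Omega\times I)}>j\,\|v\|_{L^2(\omega\times(0,T))}.$$

For fixed $\hat y$, both sides are continuous in $R$, so $\mathcal U_j$ is open. It contains the radii (16) when $k_0$ is large, so it is dense. By Baire's theorem, $\bigcap_j\mathcal U_j$ is a dense $G_\delta$ set.

For $R$ in this set, there are solutions $v_j$ with $\|v_j\|_{L^2(\Omega\times I)}=j$ and $\|v_j\|_{L^2(\omega\times(0,T))}\le1$. Suppose that every $\xi\in L^2(\Omega\times I)$ had an insensitizing control in $L^2$. By (8), the sequence $\iint\xi v_j$ would be bounded for every such $\xi$. This contradicts the uniform boundedness principle. ∎
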